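# KAM stability of quasi-periodic tori: the optimal twist condition and a counterexample to Herman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounemoura proved that a Kolmogorov non-degenerate invariant Lagrangian torus with non-resonant frequency is KAM stable. We weaken the non-degeneracy hypothesis to a necessary and sufficient condition on the frequency and the averaged twist matrix, and we lower the regularity required. We then show that analyticity and a Diophantine condition cannot replace non-degeneracy. For every non-resonant $\omega\in\mathbb R^n$, $n\ge5$, we construct a real-analytic Hamiltonian with an invariant Lagrangian torus of frequency $\omega$ such that almost every orbit leaves a fixed neighbourhood of the torus. This disproves Herman's conjecture for invariant tori. Finally, for $n\ge3$ we construct an entire Hamiltonian whose only invariant Lagrangian torus is a non-resonant quasi-periodic one.

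## 1. Introduction

Let $n\geq2$ and $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$, and let $B_r\subset\mathbb R^n$ be the ball of radius $r$ centred at $0$. Near $\mathcal T=\mathbb T^n\times\{0\}$ we consider Hamiltonians

$$H(\theta,I)=\omega\cdot I+A(\theta,I)I\cdot I, \tag{1}$$

where $A$ is a symmetric matrix and $\omega$ is non-resonant, that is, $k\cdot\omega\ne0$ for all $k\in\mathbb Z^n\setminus\{0\}$. Let $A_0$ be the mean of $A(\cdot,0)$.

A *KAM torus* is an invariant Lagrangian torus on which the flow is $C^1$-conjugate to a non-resonant linear flow. The torus $\mathcal T$ is *KAM stable* if the proportion of $\mathbb T^n\times B_\varepsilon$ filled by KAM tori tends to $1$ as $\varepsilon\to0$. All our results remain true if KAM tori are required to be Diophantine.

### Previous results

* Bounemoura [B1] proved that $\mathcal T$ is KAM stable, for any non-resonant $\omega$, if $\det A_0\ne0$ and $H\in C^m$ with $m>3n$. The tori are smooth, Gevrey or analytic when $H$ is.
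* For analytic $H$ and Diophantine $\omega$, Eliasson, Fayad and Krikorian [EFK] proved that $\mathcal T$ is always accumulated by KAM tori. They also proved that it is KAM stable if its Birkhoff normal form is Rüssmann non-degenerate. For $n=2$ no non-degeneracy is needed, by a theorem of Rüssmann (see [EFK]).
* **Herman's conjecture** [H], in the form stated in [EFK, FK, FF], asserts that a Diophantine torus of an analytic Hamiltonian is always accumulated by a set of KAM tori of positive measure. In [B1] it is recalled as an open question for $n\ge3$.
* The known counterexamples to the positive measure property give up one of the two hypotheses of the conjecture. They are either non-analytic ([EFK] for $n\geq4$, Fayad and Saprykina [FS] for $n=3$), or analytic with a very Liouville frequency (Farré and Fayad [FF], $n\geq 3$). In [EFK] and [FF] the torus is still accumulated by other quasi-periodic tori. Whether a non-resonant torus can be isolated is asked in [B1, Questions 1 and 3], and is listed as open in [FF].

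### New results

Our first theorem strengthens the main theorem of [B1] and gives the optimal hypothesis on $(\omega,A_0)$.

**Theorem 1.** *Let $\omega$ be non-resonant and $A_0$ symmetric, and consider the condition*

$$\mathbb R\omega+\operatorname{Im}A_0=\mathbb R^n. \tag{2}$$

*(a) If (2) holds and $A\in C^l$ for some $l>2n$, then $\mathcal T$ is KAM stable. If $H$ is smooth, Gevrey or analytic, the tori can be taken in the same class.*

*(b) If (2) fails, there is a $C^\infty$ Hamiltonian (1) with these data $(\omega,A_0)$ whose KAM tori have density zero at $\mathcal T$.*

If $H\in C^m$ with $m>3n$, Taylor's formula gives (1) with $A\in C^{m-2}$, and $m-2>2n$. So (a) covers every Hamiltonian treated in [B1].

The second theorem is the main result of the paper.

**Theorem 2.** *Let $\omega\in\mathbb R^n$ be any non-resonant vector, for instance a Diophantine one.*

*(a) If $n\ge5$, there are a real-analytic Hamiltonian (1) with $\operatorname{rank}A_0=n-3$ and a compact neighbourhood $W$ of $\mathcal T$ such that Lebesgue-almost every orbit starting in $W$ leaves $W$, both in the future and in the past. In particular, the union of all invariant tori contained in $W$ has measure zero.*

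*(b) If $n\ge4$, there are a real-analytic Hamiltonian (1) with $\operatorname{rank}A_0=n-2$ and a compact neighbourhood $W$ of $\mathcal T$ such that the points with a half-orbit contained in $W$ fill a proportion $O(\varepsilon)$ of $\mathbb T^n\times B_\varepsilon$.*

Thus Herman's conjecture for tori is false for $n\geq5$. Moreover, the hypothesis $\operatorname{rank}A_0=n$ of [B1] cannot be relaxed to $\operatorname{rank}A_0\geq n-2$, even for analytic $H$ and Diophantine $\omega$. We do not settle the conjecture for $n=3,4$, or its version for elliptic fixed points.

The third theorem answers Questions 1 and 3 of [B1] in the negative.

**Theorem 3.** *For every $n\ge3$ there is a real entire Hamiltonian (1), with non-resonant $\omega$, for which $\mathcal T$ is the only invariant Lagrangian torus of class $C^2$ in $\mathbb T^n\times\mathbb R^n$.*

By [EFK], the frequency in Theorem 3 is necessarily Liouville.

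### The mechanism behind Theorem 2

Recall that a function $\phi$ on $\mathbb R$ is *Gevrey-$\sigma$* if $\sup|\phi^{(p)}|\le C^{p+1}p!^{\sigma}$ for some $C$ and all $p\geq0$. For $\sigma>1$ this class contains cut-off functions.

**Theorem 4.** *Let $n\ge4$, let $\omega_1,\omega_2,\omega_3\in\mathbb R$ with $\omega_3\ne0$, and let $\phi:\mathbb R\to\mathbb R^{n-3}$ be any Gevrey-$\frac87$ map. Put*

$$\rho(s)=(\omega_1+s,\ \omega_2+s^2,\ \omega_3),\qquad \Omega(s)=(\rho(s),\phi(s)).$$

*There are vector fields $X_s$ on $\mathbb T^n$, jointly real-analytic in $(\theta,s)\in\mathbb T^n\times(-\frac12,\frac12)$, and real-analytic diffeomorphisms $\Phi_s=\mathrm{id}+u(\cdot,s)$ of $\mathbb T^n$, with $u$ periodic and jointly $C^\infty$, such that $(\Phi_s)_*X_s=\Omega(s)$ for all $s$.*

So the frequency of an *analytic* family can have a component that is constant on intervals without being constant. The reason is that the small divisors $k\cdot\rho(s)$ have very many non-real zeros. In §3 we write $\phi$, up to an analytic term, as a series of simple fractions with poles at these zeros. In §4 we realize each pole by an explicit resonant vector field and glue these local models together.

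In §5 we use staircase frequencies depending on a conserved quantity, an idea taken from the smooth examples of [EFK]. Conserved parameters also drive the analytic examples of [FF]. The proof of Theorem 2 (§§3–5) uses no KAM theory and is independent of §2 and §6.

## 2. Proof of Theorem 1

We use the following KAM theorem with parameters [B2, Theorem B]. Fix $\tau>n-1$, $l'>2\tau+2$ and $\gamma>0$. For an open ellipsoid $O\subset\mathbb R^n$, let $O_\gamma$ be the set of $\nu\in O$ at distance at least $\gamma$ from $\partial O$ such that $|k\cdot\nu|\ge\gamma|k|^{-\tau}$ for all $k\neq0$. Here and below, $|k|$ is the $\ell^1$ norm of an integer vector.

> Let $G_\nu(\theta,J)=e(\nu)+\nu\cdot J+P(\theta,J,\nu)$ on $\mathbb T^n\times B_1\times O$. If $|P|_{C^{l'}}$ is small enough, there are maps $\varphi:O_\gamma\to O$ and $\Gamma_\nu:\mathbb T^n\to B_1$, $\nu\in O_\gamma$, such that the graph of $\Gamma_\nu$ is a KAM torus of $G_{\varphi(\nu)}$ with frequency $\nu$. The Lipschitz constants in $\nu$ of $\varphi-\mathrm{id}$ and of $\Gamma$ tend to $0$ with $|P|_{C^{l'}}$.

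The constants involved depend only on $n,\tau,l',\gamma$. In particular they do not change when $O$ is translated.

**Proof of (a).** *Reduction to $\det A_0\neq0$.* We use the classical device of replacing $H$ by a function of $H$. Suppose that (2) holds and $A_0$ is singular. Then $\ker A_0=\mathbb Re$ with $\omega\cdot e\ne0$.

The Hamiltonian $H+H^2$ has the form (1), with the same regularity and with averaged matrix $A_0+\omega\omega^T$. This matrix is invertible. Indeed, if $A_0x+(\omega\cdot x)\omega=0$, the scalar product with $e$ gives $\omega\cdot x=0$. Hence $x\in\mathbb Re$, and so $x=0$.

The vector field of $H+H^2$ is $(1+2H)$ times that of $H$. So the two Hamiltonians have the same KAM tori near $\mathcal T$, and we may assume $\det A_0\ne0$. The smooth, Gevrey and analytic statements now follow from [B1]. It remains to treat $A\in C^l$.

*Normal form.* Fix a non-integer $l'\in(2n,l)$ and $\tau>n-1$ with $l'>2\tau+2$. Up to constant rescalings of the actions and of time, $H$ has the same flow as

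$$H_\varepsilon(\theta,I)=\varepsilon^{-2}H(\theta,\varepsilon I)=\varepsilon^{-1}\omega\cdot I+A(\theta,\varepsilon I)I\cdot I .$$

Let $0<\delta<1$. Choose a symmetric matrix $N(\theta)$ of trigonometric polynomials with mean zero such that $f=(A(\theta,0)-A_0-N(\theta))I\cdot I$ has $C^{l'}$ norm less than $\delta$ on $\mathbb T^n\times B_2$. As $\omega$ is non-resonant, the equation $\omega\cdot\partial_\theta F=N$ has a trigonometric polynomial solution $F$.

Let $\Psi_\varepsilon$ be the time-$\varepsilon$ map of the Hamiltonian $F(\theta)I\cdot I$. Then

$$H_\varepsilon\circ\Psi_\varepsilon=\varepsilon^{-1}\omega\cdot I+A_0I\cdot I+f_\varepsilon ,$$

where $f_\varepsilon$ is bounded in $C^l(\mathbb T^n\times B_2)$ and converges uniformly to $f$ as $\varepsilon\to0$. By interpolation, $|f_\varepsilon|_{C^{l'}}<\delta$ for small $\varepsilon$.

*Measure estimate.* Put $O=\varepsilon^{-1}\omega+2A_0B_1$ and $p(\nu)=(2A_0)^{-1}(\nu-\varepsilon^{-1}\omega)$. Substitute $I=p(\nu)+\sqrt\delta J$ and divide the Hamiltonian by $\sqrt\delta$. This gives a family $G_\nu$ with

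$$P=\sqrt\delta\,A_0J\cdot J+\delta^{-1/2}f_\varepsilon(\theta,p(\nu)+\sqrt\delta J),\qquad |P|_{C^{l'}}\le C\sqrt\delta .$$

Summing the volumes of the resonant strips gives $\mathrm{Leb}(O\setminus O_\gamma)\le C\gamma$. In both estimates $C$ is independent of $\varepsilon$.

For fixed $\gamma$ and small $\delta$ we obtain KAM tori

$$I=p(\varphi(\nu))+\sqrt\delta\,\Gamma_\nu(\theta),\qquad\nu\in O_\gamma,$$

which lie in $\mathbb T^n\times B_{1+\sqrt\delta}$. For each $\theta$, the right side differs from $p(\nu)$ by a map whose Lipschitz constant tends to $0$ with $\delta$. By Fubini's theorem, these tori cover $\mathbb T^n\times B_1$ up to a set of measure at most $C\gamma+o_{\delta\to0}(1)$, uniformly for small $\varepsilon$.

Finally, $\Psi_\varepsilon$ preserves volume and tends to the identity. Letting $\varepsilon\to0$, then $\delta\to0$, then $\gamma\to0$ proves (a).

**Proof of (b).** Take a unit vector $v$ with $v\cdot\omega=0$ and $A_0v=0$. The function $h(I)=\omega\cdot I+A_0I\cdot I$ is invariant under translations along $v$. For $v_j\in\mathbb Q^n$ close to $v$, put

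$$h_j(I)=h\Big(I-\frac{v\cdot I}{v\cdot v_j}\,v_j\Big).$$

Then $v_j\cdot\nabla h_j=0$, and the polynomial $h_j$ tends to $h$ as $v_j\to v$.

Let $\chi_j$ be smooth, supported in the shell $\{2^{-j-1}<|I|<2^{-j}\}$, and equal to $1$ on an open set $U_j$ that fills a proportion at least $1-1/j$ of the shell. Choose $v_j$ so that $|\chi_j(h_j-h)|_{C^j}\le2^{-j}$. Then $H=h+\sum_j\chi_j(h_j-h)$ is smooth, and $H-h$ is flat at $0$.

Every orbit in $\mathbb T^n\times U_j$ is a resonant linear motion, so its closure has dimension less than $n$. Hence no KAM torus meets $\mathbb T^n\times\bigcup_j U_j$, a set of density one at $\mathcal T$. ∎

## 3. Gevrey functions as series over complex resonances

Let $\rho$ be as in Theorem 4. For $k\in\mathbb Z^3$ put

$$P_k(s)=k\cdot\rho(s)=k_2s^2+k_1s+(k_1\omega_1+k_2\omega_2+k_3\omega_3).$$

Let $\Delta(z,r)\subset\mathbb C$ denote the open disc with centre $z$ and radius $r$. Put $\Delta=\Delta(0,\frac12)$ and $Q=\{\zeta\in\Delta:\operatorname{Im}\zeta>0\}$. Fix the constants

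$$M=e^{62},\qquad\delta_0=\frac1{4M},\qquad\kappa=\frac{\delta_0}{2000}.$$

For $z\in\mathbb C$ write $y_z=|\operatorname{Im}z|$ and $r_z=\kappa y_z^4$.

**Lemma 5.** *There are a constant $C_0$ and a countable set $Z^+\subset\{|z|<1,\ \operatorname{Im}z>0\}$ such that:*

1. *each $z\in Z^+$ is a root of $P_k$ for some $k=k(z)$ with $k_2\ge1$ and $|k|\le C_0y_z^{-5}$;*
2. *the closed discs $\overline\Delta(z,2r_z)$, $z\in Z^+$, are pairwise disjoint;*
3. *each $\zeta\in Q$ lies within distance $\delta_0y_\zeta^4$ of a point of $Z^+$.*

*Proof.* Let $\zeta=\xi+i\eta\in Q$. Put $k_2=\lceil 2(1+|\omega_3|)\delta_0^{-1}\eta^{-5}\rceil$, and choose $k_1\in\mathbb Z$ so that $x=-k_1/(2k_2)$ satisfies $|x-\xi|\le1/(4k_2)$. Then

$$P_k(s)=k_2\big((s-x)^2+t\big),\qquad t=\frac{k_1\omega_1+k_2\omega_2+k_3\omega_3}{k_2}-x^2 .$$

Since $\omega_3\neq0$, we can choose $k_3\in\mathbb Z$ with $0\le t-\eta^2\le|\omega_3|/k_2$. The root $z'=x+i\sqrt t$ satisfies

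$$|z'-\zeta|\le\frac1{4k_2}+\frac{|\omega_3|}{2k_2\eta}\le\frac{\delta_0}2\eta^4 .$$

In particular $|z'|<1$ and $y_{z'}\le2\eta$. As $|x|,t\le1$, we have $|k|\le Ck_2\le C_0y_{z'}^{-5}$, with constants depending only on $\omega_1,\omega_2,\omega_3$.

The roots $z'$ obtained in this way form a countable set. Let $Z^+$ be a maximal subset satisfying property 2. For $z'$ as above, maximality gives $z\in Z^+$ with $|z-z'|\le2\kappa(y_z^4+y_{z'}^4)$. This forces $y_z\le2y_{z'}\le4\eta$. Hence $|z-z'|\le544\kappa\eta^4\le\frac{\delta_0}2\eta^4$, which proves property 3. ∎

Let $Z$ be the union of $Z^+$ and its complex conjugate. The discs $\overline\Delta(z,2r_z)$, $z\in Z$, are disjoint, avoid $\mathbb R$, and lie in a bounded set. Comparing areas gives

$$\sum_{z\in Z}y_z^8<\infty. \tag{3}$$

In particular, the discs accumulate only on $\mathbb R$.

**Lemma 6.** *Let $\phi:\mathbb R\to\mathbb R$ be Gevrey-$\frac87$. There are a function $\phi_0$, holomorphic in $\Delta$ and real on $\Delta\cap\mathbb R$, and numbers $c_z$ with $c_{\bar z}=\overline{c_z}$ and $|c_z|\le C\exp(-y_z^{-6})$, such that*

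$$\phi(s)=\phi_0(s)+\sum_{z\in Z}\frac{c_z}{s-z},\qquad -\tfrac12<s<\tfrac12. \tag{4}$$

The failure of unique continuation for such series goes back to Wolff [W]; see [MS] for their role in small divisor problems. Our proof combines Dyn'kin's almost analytic extension [D] with an atomic decomposition in the spirit of [CR].

*Proof.* Put $w(\zeta)=\exp(y_\zeta^{-6})$. For a complex measure $\mu$ on the open upper half-plane, set

$$\|\mu\|=\int w\,d|\mu|,\qquad \mathcal C\mu(s)=\int\frac{d\mu(\zeta)}{s-\zeta}.$$

Since $w(\zeta)\ge1/y_\zeta$, we have $|\mathcal C\mu(s)|\le\|\mu\|$ for real $s$.

*Step 1: a continuous distribution of poles.* Multiplying by a Gevrey cut-off equal to $1$ on $[-1,1]$, we may assume that $\phi$ has compact support. Then $\phi(s)=\int\hat\phi(t)e^{its}dt$, with $|\hat\phi(t)|\le C\exp(-2c|t|^{7/8})$ for some $c>0$.

Let $\chi$ be real, smooth and even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For $\zeta=\xi+i\eta$ put

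$$F(\zeta)=\int\hat\phi(t)\,e^{it\zeta}\,\chi\big(c^{-1}\eta|t|^{1/8}\big)\,dt .$$

On the support of the integrand, $|e^{it\zeta}|\le\exp(c|t|^{7/8})$. So $F$ is a smooth extension of $\phi$, and $F(\bar\zeta)=\overline{F(\zeta)}$. Only $|t|\ge(c/(2|\eta|))^8$ contributes to $\bar\partial F$, so $|\bar\partial F(\zeta)|\le C\exp(-c'|\eta|^{-7})$ for some $c'>0$.

Let $\mu_0$ be the measure with density $\pi^{-1}\bar\partial F$ on the upper half of the unit disc. Then $\|\mu_0\|<\infty$. The Cauchy–Pompeiu formula gives

$$\phi=g+\mathcal C\mu_0+\overline{\mathcal C\mu_0}\quad\text{on }(-1,1), \tag{5}$$

where $g$ is holomorphic in the unit disc.

*Step 2: moving one pole to $Z^+$.* Let $\zeta\in Q$ and $\eta=y_\zeta$. Let $z=z(\zeta)$ be the first point, in a fixed enumeration of $Z^+$, with $|z-\zeta|\le\delta_0\eta^4$. This is a Borel function of $\zeta$. Put

$$e_\zeta(t)=\exp\big(-6i\eta^{-7}(t-\zeta)\big).$$

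If $|t-\zeta|\le\eta^4$, then $h=\operatorname{Im}t-\eta$ satisfies $|h|\le\eta^4\le\eta/8$. Taylor's formula gives

$$(\eta+h)^{-6}+6\eta^{-7}h\le\eta^{-6}+21\,(8/7)^8\le\eta^{-6}+62.$$

Therefore

$$|e_\zeta(t)|\,w(t)\le M\,w(\zeta)\qquad\text{for }|t-\zeta|\le\eta^4. \tag{6}$$

For real $s$, apply Cauchy's formula to $t\mapsto e_\zeta(t)/(s-t)$ at the points $\zeta$ and $z$. We obtain

$$\frac1{s-\zeta}=\frac{e_\zeta(z)}{s-z}+\mathcal C\sigma_\zeta(s), \tag{7}$$

where $\sigma_\zeta$ is the measure

$$\frac1{2\pi i}\,e_\zeta(t)\Big(\frac1{t-\zeta}-\frac1{t-z}\Big)\,dt\quad\text{on the circle }|t-\zeta|=\eta^4 .$$

The bracket has modulus at most $2\delta_0\eta^{-4}$. By (6), $\|\sigma_\zeta\|\le2\delta_0Mw(\zeta)=\frac12w(\zeta)$.

*Step 3: iteration.* Define $\mu_{j+1}=\int_Q\sigma_\zeta\,d\mu_j(\zeta)$, so that $\|\mu_{j+1}\|\le\frac12\|\mu_j\|$. Let $\nu_j$ be the restriction of $\mu_j$ to the complement of $Q$. Integrating (7) gives, for real $s$,

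$$\mathcal C\mu_j(s)=\mathcal C\nu_j(s)+\sum_{z\in Z^+}\frac{c_{z,j}}{s-z}+\mathcal C\mu_{j+1}(s),\qquad c_{z,j}=\int_{\{\zeta\in Q:\ z(\zeta)=z\}}e_\zeta(z)\,d\mu_j(\zeta).$$

By (6), $\sum_z|c_{z,j}|w(z)\le M\|\mu_j\|$. Summing over $j$, we get

$$\mathcal C\mu_0(s)=\mathcal C\nu(s)+\sum_{z\in Z^+}\frac{c_z}{s-z},\qquad\sum_{z\in Z^+}|c_z|\,w(z)\le2M\|\mu_0\| .$$

The finite measure $\nu=\sum_j\nu_j$ is carried by $\{|\zeta|\ge\frac12\}$, so $\mathcal C\nu$ is holomorphic in $\Delta$. Now (5) gives (4), with $\phi_0(s)=g(s)+\mathcal C\nu(s)+\overline{\mathcal C\nu(\bar s)}$. ∎

The essential point is that $6>5$: the residue $c_z$ is super-exponentially small in the order $|k(z)|$ of the resonance.

## 4. Proof of Theorem 4

Write $\theta=(\theta',\theta'')\in\mathbb T^3\times\mathbb T^{n-3}$. We use the maximum norm on $\mathbb C^n$ and the associated operator norm. Put

$$\mathbb T^n_a=\{\theta\in\mathbb C^n/2\pi\mathbb Z^n:|\operatorname{Im}\theta|<a\},\qquad R_z=\{s: r_z\le|s-z|\le2r_z\},$$

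$$S=\mathbb C\setminus\bigcup_{z\in Z}\Delta(z,r_z),\qquad S^\circ=\mathbb C\setminus\Big(\mathbb R\cup\bigcup_{z\in Z}\overline\Delta(z,r_z)\Big).$$

The set $S^\circ$ is open. The set $S$ is closed, and contains $\mathbb R$ and all the rings $R_z$.

Apply Lemma 6 to each component of $\phi$, so that now $c_z\in\mathbb C^{n-3}$. We use the right side of (4) to extend $\phi$, and hence $\Omega$, to complex $s$. The extension is meromorphic on $\Delta\setminus\mathbb R$ and satisfies $\Omega(\bar s)=\overline{\Omega(s)}$. By (3), $\sum|c_z|/r_z<\infty$, so its restriction to $S\cap\Delta$ is continuous.

### Step 1: a local model at each pole

For $z\in Z^+$ let $k=k(z)$, and put

$$P=P_k,\quad E(\theta)=e^{ik\cdot\theta'},\quad v=(0,k_2^{-1},0),\quad b=\exp(-\tfrac12y_z^{-6}),\quad\beta=-\frac{P'(z)}b\,c_z\in\mathbb C^{n-3} .$$

For $(\theta,s)\in\mathbb T^n_3\times R_z$ define

$$T_z(\theta,s)=\theta+\ell_z(\theta,s),\qquad\ell_z=\Big(iv\log\Big(1-\frac{bE}P\Big),\ \frac{i\beta}{PE}\Big).$$

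We have $P(s)=k_2(s-z)(s-\bar z)$. So on this domain

$$|P|\ge\kappa y_z^5,\qquad|E|^{\pm1}\le\exp(3C_0y_z^{-5}),\qquad|\beta|\le Cy_z^{-4}\exp(-\tfrac12y_z^{-6}).$$

Hence, for all but finitely many $z$, we have $|bE/P|<\frac12$, so that the principal logarithm is defined, and

$$\epsilon_z:=\sup_{\mathbb T^n_3\times R_z}\big(|\ell_z|+|\partial_\theta\ell_z|\big)\le\exp(-\tfrac14y_z^{-6}). \tag{8}$$

Suppose in addition that $\overline\Delta(z,2r_z)\subset\Delta$, and define

$$Y_z(\theta,s)=\Big(\rho(s)+bE(\theta)v,\ \ \phi(s)+\frac{b\beta}{P(s)}+\frac\beta{E(\theta)}\Big).$$

By the choice of $\beta$, the poles of $\phi$ and $b\beta/P$ at $z$ cancel. So $Y_z$ is entire in $\theta$ and *holomorphic in $s$ on the whole disc* $\Delta(z,2r_z)$. We claim that

$$\partial_\theta T_z(\theta,s)\,\Omega(s)=Y_z\big(T_z(\theta,s),s\big)\qquad\text{on }\mathbb T_3^n\times R_z. \tag{9}$$

Since $k\cdot v=1$, we have

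$$E\circ T_z=\frac{E}{1-bE/P},\qquad\text{that is,}\qquad \frac1E=\frac1{E\circ T_z}+\frac bP.$$

The derivative of $E$ along $\Omega(s)$ is $iPE$. Therefore

$$\partial_\theta T_z\,\Omega=\Big(\rho+\frac{bE}{1-bE/P}\,v,\ \phi+\frac\beta E\Big)=\Big(\rho+b\,(E\circ T_z)\,v,\ \phi+\frac{b\beta}P+\frac\beta{E\circ T_z}\Big),$$

which is (9).

For the conjugate poles put $\ell_{\bar z}(\theta,s)=\overline{\ell_z(\bar\theta,\bar s)}$, and define $T_{\bar z}$ and $Y_{\bar z}$ in the same way. Then (8) and (9) hold for them too. By (3) and (8), we can fix a conjugation-invariant set $Z'\subset Z$ with finite complement, on which (8) holds, such that

$$\sum_{z\in Z'}\epsilon_z\le\frac1{10}.$$

### Step 2: gluing

We now solve a nonlinear Riemann–Hilbert problem in $s$, with $\theta$ as a parameter. The method is analogous to the twistor construction [P]. It involves no further small divisors.

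Let $f$ be continuous on $R_z$ and holomorphic in its interior. It has a Laurent decomposition $f=f^++f^-$, where $f^+$ is holomorphic for $|s-z|<2r_z$, and $f^-$ is holomorphic for $|s-z|>r_z$ and vanishes at infinity. Both parts are continuous up to the boundary.

The Cauchy integrals give $|f^+|\le2\sup|f|$ on the inner circle and $|f^-|\le\sup|f|$ on the outer circle. By $f=f^++f^-$ and the maximum principle,

$$\sup|f^\pm|\le3\sup_{R_z}|f| \tag{10}$$

on the respective domains of $f^\pm$.

Let $\mathcal B$ be the Banach space, with the supremum norm, of bounded continuous maps $u:\mathbb T^n_2\times S\to\mathbb C^n$ that are holomorphic in $\theta$ for each $s\in S$ and holomorphic in $s\in S^\circ$ for each $\theta$. For $u$ in the closed unit ball of $\mathcal B$, put

$$f_z(\theta,s)=\ell_z(\theta+u(\theta,s),s)\quad(s\in R_z),\qquad\mathcal N(u)=-\sum_{z\in Z'}f_z^- ,$$

where the Laurent decomposition is taken in $s$.

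By (8) and (10), the series converges uniformly, $\mathcal N(u)\in\mathcal B$, $\|\mathcal N(u)\|\le\frac3{10}$, and $\mathcal N$ is $\frac3{10}$-Lipschitz. Let $u$ be its unique fixed point in the unit ball. Uniqueness and the symmetry of the data give $u(\bar\theta,\bar s)=\overline{u(\theta,s)}$.

For $z\in Z'$ put

$$u_z=f_z^+-\sum_{z'\in Z',\ z'\ne z}f_{z'}^- .$$

This map is holomorphic on $\mathbb T_2^n\times\Delta(z,2r_z)$ and bounded by $\frac3{10}$. On the ring we have $u_z=u+f_z$, that is,

$$T_z\big(\theta+u(\theta,s),s\big)=\theta+u_z(\theta,s),\qquad s\in R_z. \tag{11}$$

By Cauchy's estimate, $|\partial_\theta u|\le\frac3{10}$ and $|\partial_\theta u_z|\le\frac3{10}$ for $\theta\in\mathbb T_1^n$. In particular, for real $s$ the map $\Phi_s=\mathrm{id}+u(\cdot,s)$ is a real-analytic diffeomorphism of $\mathbb T^n$.

On $\mathbb T^n\times\mathbb R$, Cauchy's estimate bounds the derivatives of order $j$ of $f_z^-$ by $C_j\epsilon_zy_z^{-j}$. This is summable in $z$ by (3) and (8). So $u$ is $C^\infty$ on $\mathbb T^n\times\mathbb R$.

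### Step 3: the vector field is analytic

For $\theta\in\mathbb T^n_1$ and $s\in S\cap\Delta$ define

$$X(\theta,s)=\big(\mathbf 1+\partial_\theta u(\theta,s)\big)^{-1}\Omega(s).$$

This map is continuous, holomorphic in $\theta$, and holomorphic in $s\in S^\circ\cap\Delta$. For real $s$, $X_s=X(\cdot,s)$ is a real vector field on $\mathbb T^n$ with $(\Phi_s)_*X_s=\Omega(s)$. It remains to prove analyticity near each $s_0\in(-\frac12,\frac12)$.

Take a disc $U\subset\Delta$ centred at $s_0$, so small that every disc $\overline\Delta(z,2r_z)$ meeting $U$ has $z\in Z'$ and is contained in $\Delta$. For such $z$, differentiate (11) in $\theta$ and use (9). For $s\in R_z$ this gives

$$(\mathbf 1+\partial_\theta u_z)\,X=\partial_\theta T_z(\theta+u,s)\,\Omega(s)=Y_z(\theta+u_z,s).$$

So the formula $X=(\mathbf 1+\partial_\theta u_z)^{-1}Y_z(\theta+u_z,s)$ extends $X$ holomorphically to the whole disc $\Delta(z,2r_z)$. After these extensions, $X$ is defined on $\mathbb T_1^n\times U$. It is holomorphic in $\theta$ for every $s$, and holomorphic in $s\in U\setminus\mathbb R$.

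Fix $\theta$ and $s_*\in U\cap\mathbb R$. We check that $X(\theta,\cdot)$ is continuous at $s_*$. Continuity along $S$ is already known. So let $s_j\to s_*$ with $s_j\in\Delta(z_j,r_{z_j})$. Then $y_{z_j}\to0$, so the circles $\partial\Delta(z_j,r_{z_j})$ converge to $s_*$. They lie in $S$. By the maximum principle,

$$|X(\theta,s_j)-X(\theta,s_*)|\le\max_{s\in\partial\Delta(z_j,r_{z_j})}|X(\theta,s)-X(\theta,s_*)|\longrightarrow0 .$$

Thus $X(\theta,\cdot)$ is continuous on $U$ and holomorphic off $\mathbb R$. By Morera's theorem it is holomorphic on $U$. By Hartogs' theorem, $X$ is holomorphic on $\mathbb T_1^n\times U$. ∎

## 5. Proof of Theorem 2

It suffices to prove (a) for $n=5$ and (b) for $n=4$, in both cases with $\operatorname{rank}A_0=2$. The higher-dimensional cases follow by adding a term $\omega_jI_j+I_j^2$ for each extra degree of freedom. So let $n\in\{4,5\}$. Note that $\omega_3\neq0$, since $\omega$ is non-resonant.

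### Step 1: a curve of resonant frequencies through $\omega$

The intervals $J_j=[2^{-j},2^{-j}+4^{-j}]$, $j\ge1$, are disjoint. Let $\chi_j$ be an even Gevrey-$\frac98$ function equal to $0$ for $|s|\le2^{-j}$ and to $1$ for $|s|\ge2^{-j}+4^{-j}$. Since $\frac98<\frac87$, the norm

$$\|\chi_j\|_*=\sup_{p\ge0}\ p!^{-8/7}\sup|\chi_j^{(p)}|$$

is finite.

Choose $a_j\in\mathbb Q\omega_3$ tending to $\omega_4$ along even $j$ and to $\omega_5$ along odd $j$, so fast that $\sum_j|a_j-a_{j+2}|\,\|\chi_j\|_*<\infty$. Put

$$\phi_4=\omega_4+\sum_{j\text{ even}}(a_j-a_{j+2})\chi_j,\qquad\phi_5=\omega_5+\sum_{j\text{ odd}}(a_j-a_{j+2})\chi_j .$$

If $n=5$, let $\phi=(\phi_4,\phi_5)$. If $n=4$, use only the even indices and let $\phi=\phi_4$. Then $\phi$ is even and Gevrey-$\frac87$. The curve $\Omega=(\rho,\phi)$ satisfies $\Omega(0)=\omega$ and $\Omega'(0)=(1,0,\dots,0)$.

Suppose that $s\ne0$ and $|s|$ lies in no $J_j$ with $j$ even. Then the first sum telescopes, and $\phi_4(s)$ equals one of the $a_j$. So $\phi_4(s)\in\mathbb Q\omega_3$, and $\Omega(s)$ is resonant. The same holds for $\phi_5$ and odd $j$.

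Let $\Sigma=\{s:\Omega(s)\text{ is non-resonant}\}$. Since the $J_j$ are disjoint, we conclude that

$$\Sigma=\{0\}\quad\text{if }n=5,\qquad\quad\mathrm{Leb}(\Sigma\cap[-r,r])\le3r^2\ \text{ for all }r>0\quad\text{if }n=4. \tag{12}$$

Let $X_s$ and $\Phi_s$ be given by Theorem 4. Replacing them by $(\Phi_0)_*X_s$ and $\Phi_s\circ\Phi_0^{-1}$, we may assume that $\Phi_0=\mathrm{id}$ and $X_0=\omega$.

### Step 2: a potential that sees every resonance

**Lemma 7.** *There is a real-analytic $V:\mathbb T^n\to\mathbb R$ such that, for all $|s|<\frac12$ and all $q\in\mathbb Z^n\setminus\{0\}$, the $q$-th Fourier coefficient $L_{q,s}V$ of $V\circ\Phi_s^{-1}$ is non-zero.*

*Proof.* Let $\mathcal V$ be the real Banach space of bounded holomorphic functions on $\mathbb T^n_1$ that are real on $\mathbb T^n$. Fix $q\ne0$ and $s_0$.

The map $L_{q,s_0}$ sends $C^0(\mathbb T^n,\mathbb R)$ onto $\mathbb C$, and $\mathcal V$ is dense in that space. So there are $V_1,V_2\in\mathcal V$ and a compact interval $J$, with $s_0$ in its interior, such that the real-linear map

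$$M_s:\mathbb R^2\to\mathbb C,\qquad t\mapsto L_{q,s}(t_1V_1+t_2V_2),$$

is invertible for all $s\in J$.

The set $\mathcal O_{q,J}=\{V\in\mathcal V: L_{q,s}V\ne0\text{ for all }s\in J\}$ is open. It is also dense. Indeed, $V+t_1V_1+t_2V_2$ belongs to it unless $t$ lies on the $C^1$ curve $s\mapsto-M_s^{-1}L_{q,s}V$, which has measure zero in $\mathbb R^2$.

For each $q$, countably many such intervals $J$ cover $(-\frac12,\frac12)$. Baire's theorem concludes the proof. ∎

### Step 3: the Hamiltonian

Put

$$K(\theta,I,s)=X_s(\theta)\cdot I+s^2V(\theta).$$

Both $K$ and $\partial_sK$ vanish when $I=0$ and $s=0$. By the analytic implicit function theorem, the equation

$$H=K(\theta,I,H)$$

defines a real-analytic function $H(\theta,I)$ near $\mathcal T$ with $H(\theta,0)=0$. In this way the energy itself plays the role of the parameter $s$.

Writing $\dot X=\partial_sX_s|_{s=0}$, we find

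$$H=\omega\cdot I+(\omega\cdot I)\big(\dot X(\theta)\cdot I+V(\theta)\,\omega\cdot I\big)+O(|I|^3).$$

So $H$ has the form (1). Differentiating $\partial_\theta\Phi_s\,X_s=\Omega(s)$ at $s=0$ and averaging shows that $\dot X$ has mean $\Omega'(0)$. Hence

$$A_0I\cdot I=(\omega\cdot I)\big(I_1+\langle V\rangle\,\omega\cdot I\big),$$

where $\langle V\rangle$ is the mean of $V$. This is a product of two independent linear forms, so $\operatorname{rank}A_0=2$.

Choose $W=\mathbb T^n\times\overline B_r$ so small that on $W$

$$|H|<\tfrac12,\qquad|\partial_sK(\theta,I,H)|<\tfrac12,\qquad|\partial_{I_3}H|>\tfrac12|\omega_3|.$$

We have $dH=(1-\partial_sK)^{-1}d_{\theta,I}K$. So on $W\cap\{H=s\}$, the Hamiltonian vector field of $H$ equals that of $K_s=K(\cdot,\cdot,s)$ multiplied by a function with values in $[\frac23,2]$. A half-orbit of $H$ contained in $W$ is therefore a reparametrized complete half-orbit of $K_s$.

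### Step 4: escape

Let $\Lambda$ be the compact set of points whose forward or backward half-orbit is contained in $W$. Let $(\theta,I)\in\Lambda$, and suppose that $s=H(\theta,I)\notin\Sigma$. In particular $s\ne0$.

In the symplectic coordinates $\vartheta=\Phi_s(\theta)$, $p=(\partial_\theta\Phi_s)^{-T}I$, we have

$$K_s=\Omega(s)\cdot p+s^2V\circ\Phi_s^{-1}(\vartheta).$$

Along the flow of $K_s$ we thus have $\vartheta(t)=\vartheta(0)+t\Omega(s)$, and

$$\lim_{t\to\pm\infty}\frac{p(t)}t=-s^2\,\nabla\overline V_s(\vartheta(0)),\qquad\text{where}\quad\overline V_s(\vartheta)=\sum_{q\cdot\Omega(s)=0}(L_{q,s}V)\,e^{iq\cdot\vartheta}.$$

Since one half-orbit is bounded, $\Phi_s(\theta)$ is a critical point of $\overline V_s$. This function is real-analytic. By Lemma 7 it is non-constant, because $\Omega(s)$ is resonant. So its critical set has measure zero in $\mathbb T^n$.

Let $\pi(\theta,I)=(\theta,H(\theta,I))$. We have shown that the compact set $\pi(\Lambda)$ has a null slice over every $s\notin\Sigma$. By Fubini's theorem, $\pi(\Lambda)\setminus(\mathbb T^n\times\Sigma)$ is null. As $\pi$ is a submersion near $W$, preimages of null sets are null. Hence

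$$\mathrm{Leb}\big(\Lambda\setminus H^{-1}(\Sigma)\big)=0 .$$

If $n=5$, then $H^{-1}(\Sigma)\cap W$ lies in a hypersurface by (12). So $\mathrm{Leb}(\Lambda)=0$, which proves (a).

If $n=4$, note that $|H|\le C\varepsilon$ on $\mathbb T^4\times B_\varepsilon$. Integrating first in $I_3$ and using (12), we get

$$\mathrm{Leb}\big(\Lambda\cap(\mathbb T^4\times B_\varepsilon)\big)\le C\varepsilon^2\cdot\varepsilon^3.$$

This proves (b). ∎

These examples are consistent with [EFK]. The level $\{H=0\}=\{\omega\cdot I=0\}$ is foliated by the invariant tori $I=\text{const}$, so $\mathcal T$ is not isolated.

## 6. Proof of Theorem 3

We use the Anosov–Katok method [AK] in the Baire category form of Fathi and Herman [FH].

### A Baire space of Hamiltonians

For $1\le j\le n$ and $k\in\mathbb Z^n$ with $k_j=0$, the time-$t$ map of the Hamiltonian $I_j^2\sin(k\cdot\theta)$ is

$$S_{j,k,t}(\theta,I)=\big(\theta+2tI_j\sin(k\cdot\theta)\,e_j,\ \ I-tI_j^2\cos(k\cdot\theta)\,k\big),$$

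where $e_j$ is the $j$-th basis vector. These maps are entire and fix $\mathcal T$ pointwise. Let $\mathcal G$ be the group they generate.

In the Fréchet space of entire functions on $(\mathbb C^n/2\pi\mathbb Z^n)\times\mathbb C^n$, let $\mathcal X$ be the closure of

$$\{(\alpha\cdot I)\circ\Psi:\ \alpha\in\mathbb R^n,\ \Psi\in\mathcal G\}.$$

It is a Baire space, invariant under right composition with elements of $\mathcal G$. Each $H\in\mathcal X$ is real and has the form $\omega(H)\cdot I+O(|I|^2)$, with $\omega(H)$ continuous in $H$. For each $q\in\mathbb Z^n\setminus\{0\}$, the condition $q\cdot\omega(H)\ne0$ is open and dense. So $\omega(H)$ is non-resonant for generic $H$.

If $k\ne0$, $k_j=0$ and $k\cdot\alpha=0$, then for every real $a$,

$$\alpha\cdot I+aI_j^2\cos(k\cdot\theta)=\lim_{\delta\to0}\big((\alpha+\delta k)\cdot I\big)\circ S_{j,k,-a/(\delta\,k\cdot k)}\ \in\mathcal X. \tag{13}$$

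### A countable family of conditions

Let $\mathcal L$ be the set of Lagrangian embeddings $\iota:\mathbb T^n\to\mathbb T^n\times\mathbb R^n$ of class $C^{1,1}$ whose image is not $\mathcal T$, with the $C^1$ topology. Isotropic maps with a given $C^{1,1}$ bound form a compact metric space, in which the conditions defining $\mathcal L$ are open. So $\mathcal L$ is $\sigma$-compact.

Define a continuous map $c:\mathcal L\to\mathbb R^n$ by

$$c_j(\iota)=\int_{\mathbb T^n}\iota^*(I_j\,d\theta_1\wedge\dots\wedge d\theta_n).$$

Up to sign, the integrand is the product of the closed forms $\iota^*(I\cdot d\theta)$ and $\iota^*d\theta_i$, $i\ne j$. Hamiltonian isotopies preserve the cohomology classes of these forms. Hence $c(\Psi\circ\iota)=c(\iota)$ for $\Psi\in\mathcal G$.

Cover $\mathcal L$ by countably many compact sets $\mathcal K\subset\mathcal L$, on each of which either $c\equiv0$, or some fixed component $c_j$ never vanishes. A Lagrangian torus is invariant if and only if $H$ is constant on it. So, by compactness, the set

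$$\mathcal U_{\mathcal K}=\{H\in\mathcal X:\text{ no }\iota\in\mathcal K\text{ has an invariant image}\}$$

is open. By Baire's theorem, it suffices to show that each $\mathcal U_{\mathcal K}$ is dense.

**Case 1: $c\equiv0$ on $\mathcal K$.** The Hamiltonians $(\alpha\cdot I)\circ\Psi$ with non-resonant $\alpha$ are dense in $\mathcal X$. Suppose that $\iota\in\mathcal K$ has an invariant image for one of them. The image of $\Psi\circ\iota$ is then invariant under the flow of $\alpha\cdot I$. So it contains, and hence equals, a torus $\mathbb T^n\times\{I_0\}$.

It follows that $0=c(\iota)=\pm(2\pi)^nI_0$. The image of $\iota$ is therefore $\Psi^{-1}(\mathcal T)=\mathcal T$, a contradiction.

**Case 2: $c_j\ne0$ on $\mathcal K$.** As $n\ge3$, for each $\alpha\in\mathbb Q^n$ there is an integer vector $k\ne0$ with $k_j=0$ and $k\cdot\alpha=0$. By (13), the corresponding Hamiltonians

$$G\circ\Psi,\qquad G=\alpha\cdot I+aI_j^2\cos(k\cdot\theta),\quad a\ne0,\quad\Psi\in\mathcal G,$$

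form a dense subset of $\mathcal X$.

Along the flow of $G$, the quantities $I_j$ and $k\cdot\theta$ are constant, and $\dot I=aI_j^2\sin(k\cdot\theta)\,k$. So $I_j\sin(k\cdot\theta)=0$ on every compact invariant set of $G$.

Suppose that $\iota\in\mathcal K$ has an image invariant for $G\circ\Psi$, and let $L$ be the image of $\Psi\circ\iota$. On the relatively open subset $\{I_j\ne0\}$ of $L$ we have $\sin(k\cdot\theta)=0$. So $k\cdot d\theta$ restricts to zero there, and therefore so does $d\theta_1\wedge\dots\wedge d\theta_n$. Hence $c_j(\iota)=c_j(\Psi\circ\iota)=0$, a contradiction.

Thus a generic $H\in\mathcal X$ has the properties stated in Theorem 3. ∎
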